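\documentclass[12pt, a4paper, reqno]{amsart}

\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Analytic sonic connections]
{Analytic sonic connections in the self-similar collapse of a perfect
fluid, up to the stiff limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the spherically symmetric self-similar solutions of the
Einstein--Euler equations with pressure $p=k\rho$. Those with a regular
centre form a one-parameter family, and only exceptional members are
analytic at the sound cone. We detect such members by means of an explicit
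hyperbola that has arcs without contact with the flow. We prove that an
Evans--Coleman solution, the profile observed at the threshold of black hole
formation, exists for every $0<k\le1$. This includes the stiff fluid and the
range $k\gtrsim0.89$, where numerical studies had reached opposite
conclusions. For $k$ near $1$ we show that it crosses a node along the
dominant direction. The same curve shows that a relativistic Larson--Penston
solution exists if and only if $k<1/9$. No step is computer assisted.
\end{abstract}

\maketitle

\section{Introduction}

Consider a self-gravitating relativistic perfect fluid with density $\rho$
and pressure $p=k\rho$, where $0<k\le1$. Its spherically symmetric
self-similar motions are the orbits of a three-dimensional differential
system, whose critical points have long been classified, see
\cite{CT,OP,GNU}. The solutions that matter for gravitational collapse
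depend on a global property. They must join a regular centre to the past
sound cone of the singularity, where the system is singular, and they must
cross this cone analytically.

The best known of these connections was found numerically by Evans and
Coleman \cite{EC}, for $k=1/3$, at the threshold between dispersion and black
hole formation. Let $r$ be the areal radius, $m$ the Misner--Sharp mass and
$V$ the velocity of the fluid relative to the observers of constant $r$.
Following \cite{CCGNU}, an \emph{Evans--Coleman solution} is a self-similar
solution which is analytic at the centre and at the sound cone, and for which
$V$ has exactly one zero away from the centre. It consists of a collapsing
core inside an expanding envelope.

Whether such a solution exists for all $k$ was a matter of dispute. The
computations of Maison \cite{Ma} and of Koike, Hara and Adachi \cite{KHA}
indicated that it is lost at $k\simeq0.89$. Neilsen and Choptuik \cite{NC}
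later found it numerically beyond this value, and the stiff case $k=1$ was
computed in \cite{BCGN}. The explanation offered in \cite{CCGNU} is the
following. After a change of time, a sonic point is a critical point with two
relevant eigenvalues. Let $\kappa$ be their quotient, with the eigenvalue of
the direction followed by the solution in the denominator. If $\kappa<1$, the
solution is the only orbit with that direction. If $\kappa>1$, the point is a
node and the direction is the \emph{dominant} one. It is shared by a continuum
of orbits, in general of finite regularity, and the analytic one is hidden
among them. Numerically, $\kappa$ passes through $1$ at $k\simeq0.89$. See
\cite{Guide} for a recent account.

Our approach comes from the work of Gasull, Giacomini and Torregrosa
\cite{GGT}. They locate homoclinic and heteroclinic connections of planar
systems by fitting an algebraic curve to the separatrices of the critical
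points, and then proving that the curve is without contact. We adapt this
idea in three steps.

First, we have a line of critical points instead of one or two, and we fit
the curve to all of them at once. In suitable variables their eigendirections
form a hyperbola.

Second, we compute the contact of the flow with the cylinder over this
hyperbola. It is governed by a cubic polynomial in one variable, with
nonnegative coefficients for all $0<k\le1$.

Third, we consider the orbits that leave the centre and cross the hyperbola
before reaching the sound cone. We prove that an orbit on the boundary of
this family is analytic. The argument covers saddles, degenerate nodes and
both directions of a node, so we need not know in advance which case occurs.
This is what allows us to treat $1/3<k\le1$, where all the difficulty
described above lies.

Our main results are the following.

\begin{theorem}\label{mainEC}
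For every $0<k\le1$ there is an Evans--Coleman solution, with $\rho>0$ and
$|V|<1$. It has the following properties.
\begin{enumerate}[(i)]
\item At the sound cone $\kappa<2$. There is $k_0<1$ such that
\[
1<\kappa<2\quad\mbox{for}\quad k_0\le k\le1 .
\]
For $k=1$ one has $-1/3<V<-1/5$ on the sound cone.
\item If $k<1$, it continues analytically, without further sonic points,
either up to the future light cone of the singularity, or until the fluid
escapes to $r=\infty$ with $V\to1$ and $m/r\to0$. If $k=1$, it continues
analytically until $V\to1$ and $r^2\rho\to0$. In this whole region $V$ has
exactly one zero away from the centre, and it is negative inside and positive
outside.
\end{enumerate}
\end{theorem}

The second classical connection is a pure collapse. Let $v$ be the velocity
of the fluid relative to the orbits of the homothety, so that the sound cone
is $v^2=k$. By a \emph{Larson--Penston solution} we mean a self-similar
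solution with a regular centre, analytic for $0<v<\infty$, in which the
outward derivative of $\rho$ in the rest frame of the fluid is negative and
that of $r^2\rho$ is positive.

\begin{theorem}\label{mainLP}
Let $0<k\le1$. A Larson--Penston solution exists if and only if $k<1/9$. It
satisfies $V<0$.
\end{theorem}

The closest rigorous result is due to Guo, Had\v zi\'c and Jang \cite{GHJ}.
They construct the relativistic Larson--Penston solution, found numerically by
Ori and Piran \cite{OP}, for sufficiently small $k$. They also obtain from it
an asymptotically flat naked singularity, a question that we do not address.
In the Newtonian theory the analogue of the Evans--Coleman solution is the
first of the Hunter solutions. Sandine \cite{Sa1} constructed the Hunter
solutions of large index, and the relativistic problem is raised in
\cite{Sa2}. The critical solution of the massless scalar field was
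constructed, with computer assistance, in \cite{RT}.

Two further ideas are borrowed. The oscillation of the regular static
solutions around the singular one \cite{Ch} is also the mechanism behind
\cite{Sa1}. Barriers, combined with the sign of a resonant Taylor coefficient,
produce smooth passages through a node in \cite{MRRS,BCG,SWZ}, for planar
systems describing fluids without gravity. In our setting the sign at the
resonance $\kappa=2$ is the sign of the contact with the hyperbola.

\section{The self-similar Einstein--Euler system}

\subsection{Reduction to a differential system}

Let $u$ be the four-velocity and $n$ the outward radial unit vector
orthogonal to $u$. Write
\[
[u,n]=a\,u-\theta\,n,\qquad U=u(r),\qquad \Gamma=n(r),\qquad
1-\frac{2m}r=\Gamma^2-U^2 .
\]
Where $dr\ne0$, the spherically symmetric Einstein--Euler equations are
equivalent to
\begin{equation}\label{EE}
\begin{gathered}
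u(U)=a\Gamma-\frac m{r^2}-4\pi rp,\qquad
n(\Gamma)=\theta U+\frac m{r^2}-4\pi r\rho,\qquad n(U)=\theta\Gamma,\\
n(p)=-(\rho+p)a,\qquad u(\rho)=-(\rho+p)(\theta+2U/r).
\end{gathered}
\end{equation}
The first line is the equation for the Hessian of $r$, and the angular
Einstein equation follows from the Bianchi identity, see \cite{MS,Chr}.

Consider functions $y,V,S,B$ of a variable $\tau$, and put
\[
q=yV,\qquad P=\frac{2(1+kq)}{1+k},\qquad \alpha=k(P+y^2B).
\]
The self-similar equations are
\begin{equation}\label{tau}
\left\{
\begin{array}{l}
y_\tau=\alpha-1+q-y^2B,\\
V_\tau=B-V^2\alpha,\\
S_\tau=-S\big((1+2k+kP)V+k(1+q)yB\big),
\end{array}
\right.
\qquad S=\alpha-B .
\end{equation}
The last relation reads $(1-ky^2)B=kP-S$, and determines $B$ when $ky^2\ne1$.

\begin{lemma}\label{red}
Take a solution of \eqref{tau} with $S>0$ and $q<1$, and assume that
$\Gamma^{-2}:=1-V^2+SP$ is positive at one point. Then it is positive
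everywhere, and
\[
u=\frac\Gamma r(\partial_\tau+Vr\partial_r),\qquad
n=\frac\Gamma r(y\partial_\tau+r\partial_r),\qquad
4\pi r^2\rho=D:=\frac{\Gamma^2S(1-q)}{1+k}
\]
define a solution of \eqref{EE} with $p=k\rho$. The field $r\partial_r$ is
homothetic, and $v=1/y$.
\end{lemma}

\begin{proof}
From \eqref{tau} we get $q_\tau=(1-q)(yB+(\alpha-1)V)$, and then
\[
(\Gamma^{-2})_\tau+2V\alpha\Gamma^{-2}=S(2+P)\big(V(\alpha-kP)-kqyB\big)=0 .
\]
This proves the positivity, and gives
\[
\Gamma_\tau=V\alpha\Gamma,\qquad U_\tau=\Gamma B,\qquad
D_\tau=-\big((1+k)yB+2kV\big)D,
\]
where $U=V\Gamma$. Computing $[u,n]$ we find $a=\Gamma\alpha/r$ and
$\theta=\Gamma yB/r$. Moreover $m/r=\Gamma^2SP/2$, so $m/r+kD=\Gamma^2S$ and
$m/r-D=\Gamma^2qS$. The first two equations of \eqref{EE} become $B=\alpha-S$
and $q\alpha=q(B+S)$. The third and the fifth are the formulas for $U_\tau$
and $D_\tau$, and the fourth is the definition of $\alpha$. Finally, $u$ and
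$n$ are homogeneous of degree $-1$ in $r$, and $r\partial_r$ is parallel to
$yu-n$.
\end{proof}

The computation is reversible. Given a self-similar solution with
$\rho,\Gamma,v>0$, one takes for $\tau$ a function invariant under the
homothety with $u(\tau)=\Gamma/r$, and obtains \eqref{tau}.

For $y>0$ we introduce the variables
\[
z=\frac1{ky^2},\qquad w=(1+k)y^2B,\qquad Y=w+2kq,\qquad \sigma=\frac{1+k}kS,
\]
and the time $t$ given by $d\tau=(1+k)y\,dt$. A prime denotes $d/dt$, except
on functions of $Y$ alone. The sound cone is $z=1$, the velocity is
$V=q\sqrt{kz}$, and
\begin{equation}\label{meanY}
n(\log\rho)=-\frac\Gamma r(Y+2),\qquad n(\log r^2\rho)=-\frac\Gamma rY .
\end{equation}
The relation $S=\alpha-B$ becomes
\begin{equation}\label{sigma}
\sigma=Y+2-zw=2(1+kq)+(1-z)w,
\end{equation}
and \eqref{tau} becomes $z'=2z\Lambda$, $q'=(1-q)G$, $\sigma'=-\sigma K$, where
\begin{gather*}
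\Lambda=(1-k)(1+Y)-(1+3k)q,\qquad G=(1+kq)Y-(1+k)q,\\
K=k(1+q)Y+(1+5k)q .
\end{gather*}
Differentiating \eqref{sigma} we arrive at the system that we will study,
\begin{equation}\label{sis}
\left\{
\begin{array}{ccl}
z'&=&2z\Lambda,\\
q'&=&(1-q)G,\\
Y'&=&-(Y+2)K+\dfrac{2z}{1-z}\,\Phi .
\end{array}
\right.
\end{equation}
Here $\Phi=w\Lambda-(1+kq)K-k(1-q)G$. The terms in $q^2$ cancel, and
\begin{gather*}
\Phi=Y\big((1-k)Y+1-3k\big)-qN(Y),\\
N(Y)=(1+5k)Y+c,\qquad c=1+6k-3k^2>0 .
\end{gather*}
The last equation of \eqref{sis} can also be written as
\begin{equation}\label{w}
w'=\frac{2\Phi}{1-z}-w(K+2\Lambda).
\end{equation}

The planes $z=0$ and $q=1$ are invariant. So are the line $q=Y=0$, which is
the singular static solution, and the line
\[
q=q_0:=-\frac2{1+3k},\qquad Y=-2,
\]
which is the flat Friedmann solution. We say that an orbit lies in a subset
of the $(q,Y)$-plane when its projection does.

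\subsection{The regular centre}

At a regular centre $v\to0$, $\alpha\to0$ and the contraction is isotropic,
that is $r\theta/U\to1$. Hence $(z,q,Y)\to(0,q_0,-2)$. In the variables
$(z,q,\sigma)$ this critical point has the eigenvalue $-3(1+k)$ and the
semisimple double eigenvalue $2(1+k)$. Its unstable manifold is analytic. The
flow on it is analytically linearizable by Poincar\'e's theorem, because two
equal positive eigenvalues have no resonances, see \cite[Chap.~I]{IY}.

So the orbits of this manifold with $\sigma>0$ and $z\ge0$ form a family
$\gamma_\eps$, $\eps\ge0$, which near the centre is analytic in $\eps$ and in
$\zeta=e^{2(1+k)t}$. With $\eps_F=(1+3k)/(2+2k)$ one has
\begin{equation}\label{centre}
\begin{gathered}
z=\eps\zeta(1+O(\zeta)),\qquad \sigma=\zeta+O(\zeta^2),\qquad
Y+2=\Big(1-\frac\eps{\eps_F}\Big)\zeta+O(\zeta^2),\\
q-q_0=\frac{3(1+k)}{5(1+3k)^2}\,(Y+2)+O(\zeta^2).
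\end{gathered}
\end{equation}
The orbit $\gamma_{\eps_F}$ is the Friedmann solution, and $\gamma_0$ lies in
$z=0$.

\begin{lemma}\label{regular}
For $\eps>0$ the spacetime given by $\gamma_\eps$ extends analytically to
$r=0$, at all times before the central density blows up.
\end{lemma}

\begin{proof}
Define $\chi>0$ by $(\log\chi)'=(1+k)(1-kzq^2)/(1-kzq)$, normalized so that
$\chi^2=\zeta+O(\zeta^2)$. Then $z,q,\sigma$ are analytic functions of
$\chi^2$. The function $\hat t=-r/\chi$ is annihilated by $n-Vu$, which is
parallel to $\nabla r$. Thus the metric is
\[
-\frac{\chi^2(1-kzq)^2}{kz\,\Gamma^2(1-V^2)(1-q)^2}\,d\hat t^{\,2}
+\frac{dr^2}{1-2m/r}+r^2d\Omega^2 .
\]
Its first coefficient, $\hat t^{\,2}\rho$, $u(\hat t)$ and $\hat t\,u(r)/r$ are
analytic and nonzero functions of $\chi^2=r^2/\hat t^{\,2}$ near $0$. The
function $m/r$ is analytic in $\chi^2$ and vanishes at $0$. Hence the metric,
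$u$ and $\rho$ are analytic in Cartesian coordinates for $\hat t<0$, and the
central density is a multiple of $\hat t^{-2}$.
\end{proof}

\section{A hyperbola without contact}

\subsection{The contact polynomial}

A solution of \eqref{sis} which is smooth at $z=1$ must have $\Phi=0$ there.
Let $Y_p=-c/(1+5k)\in(-2,0)$ be the zero of $N$. Since
\begin{equation}\label{pole}
\Phi(q,Y_p)=\frac{3kc(1+k)^2}{(1+5k)^2}>0,
\end{equation}
the curve $\Phi=0$ is the hyperbola
\[
q=h(Y):=\frac{Y\big((1-k)Y+1-3k\big)}{N(Y)} .
\]
We put $\delta=h(Y)-q$, so that $\Phi=N\delta$. With $\ell=1+k-kY$ we have
$G=Y-\ell q$, and eliminating $q$ gives the identities
\begin{align}
\ell\,\Phi&=NG-kY(Y+2)\big((1-k)Y+4\big),\label{idPhi}\\
\ell K&=Y\big(1+6k+k^2+k(1-k)Y\big)-(1+5k+kY)G.\label{idK}
\end{align}
In particular,
\begin{equation}\label{Kneg}
K<0\quad\mbox{if}\quad -2\le Y<0\quad\mbox{and}\quad G\ge0 .
\end{equation}

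\begin{lemma}\label{contact}
On the hyperbola, for every $z\ne1$,
\[
\delta'=-(1+k)(1+3k)\,\frac{Y(Y+2)E(Y)}{N(Y)^3},
\]
where
\begin{align*}
E(Y)={}&(1-k)(1+4k+k^2)Y^3+3(1+5k-k^2+3k^3)Y^2\\
&+3c(1+k^2)Y+c(1+3k^2).
\end{align*}
Consequently, for all $0<k\le1$ the arc $\cH=\{q=h(Y),\ Y>0\}$ is without
contact, and $\delta'<0$ on it.
\end{lemma}

\begin{proof}
When $\Phi=0$ the variable $z$ disappears from the last two equations of
\eqref{sis}, and $\delta'=-h'(Y)(Y+2)K-(1-q)G$. Substituting $q=h(Y)$ we obtain
\begin{align*}
NG&=kY(Y+2)\big((1-k)Y+4\big),\\
NK&=Y\big(k(1-k)Y^2+cY+1+3k-9k^2-3k^3\big),\\
N\cdot(1-q)&=c+8kY-(1-k)Y^2,\\
N^2h'&=(1-k)\big((1+5k)Y^2+2cY\big)+(1-3k)c .
\end{align*}
In $N^3\delta'/(Y(Y+2))$ the terms of degree four cancel, and what remains is
$-(1+k)(1+3k)E$. The coefficients of $E$ are nonnegative and $E(0)>0$.
\end{proof}

\subsection{Crossing the sound cone}

Let $p_*=(q_*,Y_*)$ be a point of the hyperbola with $\Lambda>0$. Near $p_*$ we
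use $x=1-z$ and the time $s=-\log x$. Then
\begin{equation}\label{ssys}
\frac{dq}{ds}=x\frac{(1-q)G}{2z\Lambda},\qquad
\frac{dY}{ds}=\frac{N\delta}\Lambda-x\frac{(Y+2)K}{2z\Lambda},\qquad
\frac{d\delta}{ds}=\mu\delta-x\beta,
\end{equation}
where
\[
\mu=\frac{Nh'(Y)}\Lambda,\qquad
\beta=\frac{h'(Y)(Y+2)K+(1-q)G}{2z\Lambda}.
\]
We write $\mu_*$ and $\beta_*$ for their values at $p_*$ and $z=1$. Notice that
$\mu_*=\Phi_Y/\Lambda$, and that $\beta_*$ has the sign of $-\delta'$ in
Lemma~\ref{contact}.

Let us relate $\mu_*$ to the quotient $\kappa$ of the introduction. In the
variables $(z,q,\sigma)$, the vector field multiplied by $x$ is polynomial and
vanishes on the line $z=1$, $\sigma=2(1+kq)$. By \eqref{sigma}, $w$ is the slope
with which an orbit approaches this line. By \eqref{w}, the roots of
$\Phi(q_*,\cdot)$ give eigendirections. The eigenvalue of the direction $Y_*$
is $-2\Lambda$, and the other one is $-2\Lambda+2\Phi_Y$. Hence
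\begin{equation}\label{kappa}
\kappa=1-\mu_* .
\end{equation}

\begin{lemma}\label{BB}
If $\mu_*>-1$, there is exactly one solution with $(q,Y)=p_*+O(x)$ as
$x\downarrow0$. It is analytic at $x=0$, and
\[
\delta=\frac{\beta_*}{1+\mu_*}\,x+O(x^2).
\]
\end{lemma}

\begin{proof}
For $\xi=(q,Y)-p_*$ the system reads $x\,d\xi/dx=F(x,\xi)$, with $F$ analytic
and $F(0,0)=0$. The Briot--Bouquet theorem \cite[Chap.~4]{IKSY} gives an
analytic solution with $\xi(0)=0$ whenever $J=\partial_\xi F(0,0)$ has no
positive integer eigenvalue. Here the eigenvalues are $0$ and $-\mu_*<1$.

The difference of two solutions of size $O(x)$ solves a linear system with
matrix $(J+O(x))/x$. If it is not zero, its norm is bounded below by a multiple
of $x^b$, for any $b\in(\max(0,-\mu_*),1)$. This proves uniqueness. The
expansion of $\delta$ follows from \eqref{ssys}.
\end{proof}

The next result is the key to both theorems. It shows that a limit of orbits
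which meet the hyperbola is analytic, even in the dominant direction of a
node.

\begin{proposition}\label{limit}
Let $\eps_j\to\eps>0$ and let $z_j<1$ tend to $1$. Assume that, for
$0<z\le z_j$, the orbits $\gamma_{\eps_j}$ lie in a fixed compact set on which
$\Lambda>0$, and that $\gamma_{\eps_j}$ meets the hyperbola at a point $p_j$ when
$z=z_j$. Then $\gamma_\eps$ tends to a point $p_*=(q_*,Y_*)$ of the hyperbola as
$z\uparrow1$, and the first coordinate of $p_j$ tends to $q_*$. Assume also
that $\delta\ge0$ on $\gamma_\eps$ for $z$ near $1$. Then:
\begin{enumerate}[(i)]
\item If $\mu_*<0$, then $p_j\to p_*$.
\item If $\beta_*>0$, then $\mu_*>-1$.
\item If $\mu_*>-1$, then $\gamma_\eps$ is analytic at $z=1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By continuous dependence, $\gamma_\eps$ is defined for $0<z<1$ and lies in the
same compact set. For $z\ge1/2$ the derivative $dq/dz$ is uniformly bounded on
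all these orbits. So $q=q_*+O(x)$ on $\gamma_\eps$, and $q$ is uniformly close
to $q_*$ on $\gamma_{\eps_j}$ when $j$ and $s$ are large. On $\gamma_\eps$,
\[
\frac{dY}{ds}=\frac{\Phi(q_*,Y)}{\Lambda}+O(x).
\]
For large $s$, a level of $Y$ where $\Phi(q_*,Y)\ne0$ can be crossed in one
sense only. By \eqref{pole} there are at most two other levels. Hence $Y$ has
a limit $Y_*$, and $\Phi(q_*,Y_*)=0$.

(i) If $\mu_*<0$ and $d>0$ is small, the flow enters the strip $|Y-Y_*|\le d$
as soon as $x$ and $|q-q_*|$ are small enough. So, for large $j$, the orbit
$\gamma_{\eps_j}$ stays in the strip from some fixed time until it reaches
$p_j$.

(ii) The function $\eta=\delta/x\ge0$ satisfies
\begin{equation}\label{eta}
\frac{d\eta}{ds}=(1+\mu)\eta-\beta .
\end{equation}
Suppose that $\mu_*\le-1$. The equation for $Y$ gives $Y-Y_*=O(e^{-s/2})$, so
$|\mu-\mu_*|$ is integrable in $s$. For large $s$ we have
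$d\eta/ds\le|\mu-\mu_*|\eta-\beta_*/2$. Then $\eta$ becomes negative, a
contradiction.

(iii) It suffices to prove that $\eta$ is bounded on $\gamma_\eps$. In that case
$dY/ds=O(x)$, so $Y=Y_*+O(x)$ and Lemma~\ref{BB} applies.

Suppose that $\eta$ is unbounded. Fix a small $d>0$, then a much smaller
$d_1>0$, and let
\[
\mathcal U=\{|Y-Y_*|\le d,\ |q-q_*|\le d_1,\ 0<x\le d_1\}.
\]
By \eqref{ssys} and \eqref{eta} there is $L>0$ such that, in
$\mathcal U\cap\{\eta\ge L\}$, the function $\eta$ increases and $dY/ds$ has the
sign of $N$. Hence $\eta>L$ on $\gamma_\eps$ for all large $s$.

If $\mu_*>0$, then $h'$ has the sign of $N$ in $\mathcal U$. So $h(Y)$ increases
to $q_*$ along $\gamma_\eps$, and $\delta<q_*-q=O(x)$. This contradicts the
assumption.

If $\mu_*\le0$, fix a large time $s_1$. For large $j$, the orbit
$\gamma_{\eps_j}$ is in $\mathcal U\cap\{\eta>L\}$ at that time, and it keeps
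$|q-q_*|<d_1$ afterwards. It has $\delta>0$ while it stays in $\mathcal U$. So
it must leave the strip $|Y-Y_*|\le d$ before reaching $p_j$. When $\mu_*<0$
this was excluded in (i). When $\mu_*=0$ we have
$\Phi(q_*,Y)=(1-k)(Y-Y_*)^2$, with $k<1$ by \eqref{pole}. Thus $\Phi>0$ and
$dY/ds>0$ at all points of the compact set with $|Y-Y_*|\ge d$,
$|q-q_*|\le d_1$ and $x\le d_1$. An orbit that leaves the strip can then
neither return to it nor meet the hyperbola. This is again a contradiction.
\end{proof}

\section{The Evans--Coleman solution}

\subsection{A first approach to the connection}

We work in the open region
\[
\cR=\{q_0<q<1,\ G>0\}\setminus\{Y>0,\ \delta\le0\}.
\]
In $\cR$ we have $Y>-2$, $1+kq>1/2$ and $q'>0$.

\begin{lemma}\label{region}
Let $0\le\eps<\eps_F$.
\begin{enumerate}[(i)]
\item $\Lambda>1-k$ in $\cR$ and on $\cH$.
\item The orbit $\gamma_\eps$ starts in $\cR$. While $z<1$, it can leave $\cR$
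only by crossing $\cH$ transversally.
\item The orbit $\gamma_0$ leaves $\cR$.
\item If $k=1$, then $\Lambda\ge4/127$ on $\gamma_\eps$ while it stays in $\cR$
and $z<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $\Lambda-(1-k)=(1-k)Y-(1+3k)q$. At the points of $\cR$ with
$Y\le0$,
\begin{equation}\label{line}
q<0\quad\mbox{and}\quad Y>\frac{(1+k)q}{1+kq}>(1+3k)q,
\end{equation}
and the claim follows. For $Y>0$ we use $q\le h(Y)$ and
\[
(1-k)Y-(1+3k)h(Y)=\frac{kY\big(2(1-k)Y+5+3k^2\big)}{N}>0 .
\]

(ii) The first claim follows from \eqref{centre}. The orbit cannot return to
$q=q_0$, and it cannot reach the invariant sets $q=1$ and $q=Y=0$. On $G=0$
with $q_0<q<0$ we have $-2<Y<0$. There $\Phi>0$ by \eqref{idPhi} and $K<0$ by
\eqref{Kneg}, so $G'=(1+kq)Y'>0$. On $G=0$ with $q>0$ we have $Y>0$, $\ell>0$
and $\Phi<0$, so these points are not in the closure of $\cR$. Only $\cH$
remains, and Lemma~\ref{contact} applies.

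(iii) On $\gamma_0$ we have $Y'=-(Y+2)K$. Suppose that it stays in $\cR$. If
$q$ becomes positive, then from that time on $Y>0$, $q$ increases and
$Y'\le-2q$, which is absurd. So $q<0$. Where $Y\ge1$ we have $|K|\le Cq'$, and
hence $Y$ is bounded. Since $q$ is monotone, the $\omega$-limit set is a single
point of $G=0$. It is a critical point, so by \eqref{Kneg} it is the origin.
But the characteristic polynomial of the origin in the plane $z=0$ is
\[
\lambda^2+(1+3k)\lambda+2(1+6k+k^2),
\]
with discriminant $k^2-42k-7<0$. The origin is a focus, and this is
incompatible with $q<0$.

(iv) For $k=1$ we have $q_0=-1/2$, $\Lambda=-4q$ and $h(Y)=-Y/(3Y+2)$, so $q<0$
in $\cR$. Also $\Phi>0$ in $\cR$. For $Y\le0$ this holds because $\Phi$ is affine
in $q$, with $\Phi(-1/2,Y)=Y+2$ and $\Phi(0,Y)=-2Y$. Thus $Y'\ge-(Y+2)K$. On the
segment $Y=5q+1/2$, $-1/2<q<-3/31$, we get
\[
Y'-5q'\ge-\tfrac12(Y+2)(3+31q)>0 .
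\]
By \eqref{centre} the orbit starts with slope $40/3$, so it stays above this
segment. If it reaches $q=-3/31$, it does so with $Y\ge1/62$. This inequality
persists, because $K<2Y(Y-2)/(3Y+2)<0$ in $\cR\cap\{0<Y<2\}$. Therefore
$q\le h(1/62)=-1/127$ throughout.
\end{proof}

Let $\cO$ be the set of $\eps\in[0,\eps_F)$ such that $\gamma_\eps$ crosses $\cH$
before $z=1$. By Lemma~\ref{region} it is open in $[0,\eps_F)$ and contains
$0$. To bound the corresponding orbits, uniformly up to $k=1$, we use a second
algebraic surface without contact.

\begin{lemma}\label{bound}
There are constants $M$, $Y_1$ and $k_0<1$, independent of $k$, such that the
following holds on every $\gamma_\eps$ with $\eps\in\cO$, until it leaves $\cR$.
\begin{enumerate}[(i)]
\item $Y'\le3M(Y+2)^2$ wherever $Y\ge32$.
\item If $k_0\le k\le1$, then $Y\le Y_1$. Moreover $h'<0$ on $[0,Y_1]$.
\end{enumerate}
\end{lemma}

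\begin{proof}
(i) Put $\Psi=z\Phi/(1-z)$, so that $Y'=2\Psi-(Y+2)K$. On the surface
$\Psi=M(Y+2)^2$, with $0<z<1$, we have $\Phi>0$ and
\[
\Phi\cdot\Big(\log\frac{\Psi}{(Y+2)^2}\Big)'=2M(Y+2)Q_1+Q_2,
\]
where
\begin{align*}
Q_1&=(\Lambda+\Phi_Y)(Y+2)-2\Phi\\
&=(1-k)Y^2+(6-4k+2kq)Y+4-8k-2(1+2k+3k^2)q,\\
Q_2&=2\Lambda\Phi-(1-q)NG-\big((Y+2)\Phi_Y-2\Phi\big)K .
\end{align*}
Let $Y\ge32$, $q_0\le q\le1$ and $X=1+(1-k)Y$. Since $2kq\ge-1$, we have
$Q_1\ge XY-16\ge XY/2$. The quantities $|\Lambda|$, $|\Phi_Y|$ and $|\Phi|/Y$ are
at most $CX$, and $|N|$, $|G|$, $|K|$ and $X$ are at most $CY$, with $C$
absolute. Hence $|Q_2|\le C'XY^2$, with $C'$ absolute.

Take $M>\max(C,C')$. Then the above derivative is positive, and $Y'>0$ when
$\Psi\ge M(Y+2)^2$. So an orbit cannot leave the set
$\{Y\ge32,\ \Psi\ge M(Y+2)^2\}$ while it is in $\cR$ and $z<1$. As $\Psi=0$ on
$\cH$, the orbits with $\eps\in\cO$ never enter this set. This gives (i).

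(ii) Where $q\le0$ and $Y\ge32$ we have $q'\ge Y/2$, and (i) gives
$d\log(Y+2)/dq\le7M$. Since $q_0>-2$, it follows that $Y\le Y_1:=34e^{14M}$ as
long as $q\le0$. By the formula for $N^2h'$ in the proof of
Lemma~\ref{contact}, there is $k_0<1$ such that $h'<0$ on $[0,Y_1]$ for
$k\ge k_0$. Then $\cR\cap\{Y\le Y_1\}\subset\{q<0\}$, so the orbit does not
reach $q=0$ inside $\cR$.
\end{proof}

\subsection{Proof of Theorem~\ref{mainEC}: the connection and item (i)}

Let $[0,\eps_*)$ be the connected component of $0$ in $\cO$. Then
$0<\eps_*\le\eps_F$ and $\eps_*\notin\cO$. So $\gamma=\gamma_{\eps_*}$ either is
the Friedmann solution, or stays in $\cR$ as long as it is defined and $z<1$.
Take $\eps_j\uparrow\eps_*$, and let $z_j$ and $p_j\in\cH$ be the value of $z$ and
the point at which $\gamma_{\eps_j}$ leaves $\cR$.

For $z\le z_j$ these orbits lie in a fixed compact set on which $\Lambda>0$. If
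$k=1$, this follows from Lemmas~\ref{region}.(iv) and \ref{bound}.(ii). If
$k<1$, then in $\cR$ we have $\Lambda>1-k$ and $\Lambda\ge(1-k)(1+Y)-4$, so
$\Lambda/(Y+2)$ has a positive lower bound. By Lemma~\ref{bound}.(i),
$d\log(Y+2)/d\log z$ is bounded above where $Y\ge32$. By \eqref{centre}, $Y<0$
on a fixed interval $0<z\le z_0$. Hence $Y$ is uniformly bounded.

If a subsequence of $z_j$ had a limit smaller than $1$, then $\gamma$ would
meet the closure of $\cH$ before $z=1$, which it does not. So $z_j\to1$, and by
Proposition~\ref{limit} the orbit $\gamma$ tends to a point $(q_*,Y_*)$ of the
hyperbola. Here $q_*<1$, because $d\log(1-q)/d\log z$ is bounded.

We claim that $Y_*\ge0$. If $q_*\ge0$, this follows from $G\ge0$. Let $q_*<0$.
A limit point of the $p_j$ gives a nonnegative root of $\Phi(q_*,\cdot)$. This
polynomial has constant term $-cq_*>0$, and its coefficient of $Y^2$ is
$1-k\ge0$. So all its roots are positive, and the claim holds.

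In particular $\gamma$ is not the Friedmann solution, and it lies in $\cR$. For
$z$ near $1$ it satisfies $\delta>0$, by the definition of $\cR$ when $Y>0$ and
by \eqref{idPhi} when $Y\le0$.

Next we exclude $Y_*=0$, which would imply $q_*=0$. If $k\le1/3$, then
$\mu_*=(1-3k)/(1-k)\ge0$. By Proposition~\ref{limit}.(iii) and the uniqueness in
Lemma~\ref{BB}, $\gamma$ would be the line $q=Y=0$, which is false. If $k>1/3$,
then $h'(0)<0$, and near the origin the points of $\cR$ satisfy $q<0$ and
$|Y|\le C|q|$. So $|dq/dz|\le C'|q|$, and $q$ cannot tend to zero as
$z\uparrow1$.

Therefore $(q_*,Y_*)\in\cH$, and $\beta_*>0$ by Lemma~\ref{contact}. Items (ii)
and (iii) of Proposition~\ref{limit} show that $\mu_*>-1$ and that $\gamma$ is
analytic at $z=1$. Since $z'>0$ there, $y,V,S,B$ are analytic in $\tau$. By
Lemmas~\ref{red} and \ref{regular} we have a spacetime with $\rho>0$, analytic
at the centre and across the sound cone.

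By \eqref{kappa}, $\kappa<2$. If $k\ge k_0$, Lemma~\ref{bound}.(ii) gives
$h'(Y_*)<0$, that is $\kappa>1$. For $k=1$ we have $\mu_*=(1+3q_*)/(2q_*)$ and
$V=q_*$ on the sound cone, so $-1<\mu_*<0$ means $-1/3<V<-1/5$. This proves
(i). The zeros of $V$ are counted in the next subsection.

\subsection{Proof of Theorem~\ref{mainEC}.(ii)}

On $\cH$ we have
\[
w=\frac{(1+k)Y\big((1+2k)Y+1+3k\big)}{N}>0 .
\]
By Lemma~\ref{BB}, $\delta<0$ just after the sound cone. So $\gamma$ enters the
region
\[
\cS=\{Y>0,\ h(Y)<q<1,\ w>0\},
\]
in which $\Phi<0$. It stays in $\cS$ while $z>1$. Indeed, the flow enters $\cS$
through $\cH$ by Lemma~\ref{contact}. It also enters through the segment $w=0$,
$0<q<1$, by \eqref{w}, because $\Phi<0$ there. The rest of the boundary is
invariant. By \eqref{sigma} and $\sigma>0$ we have $0<w<4/(z-1)$. Hence the
solution can cease to exist at a finite time $t_1$ only if $z$ approaches $1$.

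\smallskip
\emph{Step 1. If $k<1$, the solution exists for all $t$.} In this case $\cS$ is
bounded. Suppose that $z\to1$ as $t\uparrow t_1$. Then $z-1\le C(t_1-t)$ and $q$
has a limit. By \eqref{w} and $\Phi<0$, the bounded function $w$ has a limit and
$|\Phi|/(z-1)$ is integrable. So $\Phi\to0$, and the limit point is in the
closure of $\cH$. There $\Lambda\ge1-k$, so $z$ increases near $t_1$. This is a
contradiction.

\smallskip
\emph{Step 2. The function $q$ has exactly one zero.} We know that $q'>0$ for
$z\le1$. In $\cS\cap\{q\le0\}$ we have $q'\ge Y/2+|q|>0$ and $z'\ge0$. So we only
have to exclude that $q<0$ for all $t$, a case in which the solution is global
also when $k=1$.

In that case $h(Y)<0$, which forces $k>1/3$. The functions $Y$ and $|q|$ are
integrable at $+\infty$ and have bounded derivatives, so $(q,Y)\to(0,0)$. The
quotient $\omega=-q/w$ lies in $(0,1/(2k))$, and by \eqref{w}
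\[
\omega'\le-\frac{(1-q)G}w+\omega(K+2\Lambda)=-1+(1-k)\omega+o(1)
\le-\frac{3k-1}{2k}+o(1).
\]
This is impossible for a positive function.

Thus $V=q\sqrt{kz}$ changes sign exactly once. Since
$V_\tau=\alpha(1-V^2)-S$, the levels $V=\pm1$ can only be crossed downwards. As
$V$ starts at $0$ and is eventually positive, $|V|<1$.

\smallskip
\emph{Step 3. The end of the solution for $k<1$.} After the sound cone and the
zero of $V$ we have $0<y<k^{-1/2}$, $0<V<1$, $B>0$ and $0<S<kP$.

Assume first that $\tau\to\infty$ as $t\to\infty$. Then $\int V\,d\tau=\infty$.
Otherwise $V\to0$, because $V_\tau\ge-S$ is bounded below, and
\[
y_\tau\le kP-1+q\longrightarrow-\frac{1-k}{1+k},
\]
which contradicts $y>0$. Since $S_\tau\le-VS$, we get $S\to0$. Since
$\alpha\ge2k/(1+k)$, the equation $V_\tau=\alpha(1-V^2)-S$ gives $V\to1$. Along a
fluid line $d\log r/d\tau=V$, and $u(m)=-4\pi r^2pU<0$ by \eqref{EE}. So
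$r\to\infty$ and $m/r\to0$.

Assume now that $\tau\to\tau_0<\infty$. Then $y_\tau$ is bounded and
$\int y\,dt<\infty$, so $y\to0$. System \eqref{tau} is regular for $|y|\le1$, and
the solution continues analytically through $\tau_0$. At $\tau_0$ it is in the
rectangle
\[
0\le V<1,\qquad 0<S\le S_0:=\frac{2k}{1+k}.
\]
Consider this rectangle for $-1\le y\le0$, where $-1<q\le0$ and $kP\le S_0$. The
corner $(V,S)=(0,S_0)$ is the static solution and cannot be reached. On the
rest of the side $V=0$ we have $V_\tau=B>0$. On the rest of the side $S=S_0$ we
have $yB\ge0$ and $S_\tau<0$. Finally, with
$\vartheta=(1-k)y^2/(1-ky^2)\in[0,1]$,
\[
y_\tau=q-1+(1-\vartheta)kP+\vartheta S\le S_0-1<0 .
\]
So the solution stays in the rectangle, with $V>0$, until $y=-1$. There the
homothetic field is null, outgoing and future directed. This hypersurface is
the future light cone of the singularity.

\smallskip
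\emph{Step 4. The end of the solution for $k=1$.} Once $q>0$ we have
$G=(1+q)w+2q^2>0$, $K>0$ and $z'=-8zq$. So $z\downarrow1$ at a finite time $t_1$,
while $(z-1)w=2(1+q)-\sigma$ increases. Hence $w\ge C/(t_1-t)$ for some $C>0$,
and the integrals of $G$ and $Y$ diverge. From $q'=(1-q)G$ and $D'=-2YD$ we get
$q\to1$ and $D\to0$. Thus $V\to1$ and $r^2\rho\to0$, which ends the proof of
Theorem~\ref{mainEC}. \qed

\begin{remark}
(i) We have proved the existence of a solution with the two properties that
define the Evans--Coleman solution. We have not proved that it is unique, nor
that it has a single unstable mode.

(ii) Our constant $k_0$ is not sharp, and we do not decide which alternative of
Theorem~\ref{mainEC}.(ii) holds for a given $k<1$. According to the numerical
results of \cite{CCGNU}, $\kappa>1$ for $k\gtrsim0.89$, and the second
alternative holds for $k\gtrsim0.28$.
\end{remark}

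\section{The Larson--Penston solution}

By \eqref{meanY}, a Larson--Penston solution is an orbit $\gamma_\eps$,
analytic for $0<z<\infty$, on which $-2<Y<0$. We now use an arc of the other
branch of the hyperbola,
\[
\cL=\{q=h(Y),\ -2<Y<Y_p\}.
\]
By \eqref{idPhi}, a point of the hyperbola with $-2<Y<0$ has $G>0$ if it belongs
to $\cL$, and $G<0$ otherwise.

\subsection{The flow on the second arc}

\begin{lemma}\label{arcL}
\begin{enumerate}[(i)]
\item If $k\ge1/9$, then $\delta'<0$ on $\cL$. If $k<1/9$, then $\delta'$ has
exactly one zero $Y_c$ on $\cL$. It is simple, and $\delta'$ has the sign of
$Y_c-Y$.
\item $\Lambda+\Phi_Y>0$ on $\cL$. Hence $\mu_*>-1$ at its points with
$\Lambda>0$.
\item Let $0\le\eps<\eps_F$. Near the centre, $\gamma_\eps$ has $\delta<0$ if
$k\ge1/9$, and $\delta>0$ if $k<1/9$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{contact}, $\delta'$ has the sign of $-E$ on $\cL$. We have
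\begin{gather*}
E(-2)=(9k-1)(1+k)^3,\qquad
E(Y_p)=\frac{9k^2c(1+k)^3(1+6k+k^2)}{(1+5k)^3}>0,\\
E'(Y_p)=-\frac{3kc(1+k)^2(1+8k-3k^2)}{(1+5k)^2}<0 .
\end{gather*}
Since $E'$ is convex, it vanishes at most once on $(-\infty,Y_p)$, passing from
positive to negative values. The claim follows.

(ii) On the hyperbola,
\[
N\cdot(\Lambda+\Phi_Y)=\big(3(1-k)Y+2-4k\big)N-(2+8k)Y\big((1-k)Y+1-3k\big).
\]
The coefficient of $Y^2$ is $(1-k)(1+7k)\ge0$. The value at $-2$ is
$-6k(1+k)^2$, and the value at $Y_p$ is negative by \eqref{pole}. So this
polynomial is negative on $(-2,Y_p)$, where also $N<0$.

(iii) Near the centre use the coordinates $(z,Y,\delta)$. Then
$\delta'=f(Y)+g\,\delta$, where $f$ is the function of Lemma~\ref{contact} and
$g$ is analytic, with value $(1-q_0)G_q=-3(1+k)$ at the centre. Since
$\delta\to0$ as $t\to-\infty$,
\[
\delta(t)=\int_{-\infty}^tf(Y(t_1))\exp\Big(\int_{t_1}^tg\Big)\,dt_1 .
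\]
As $Y>-2$ on $\gamma_\eps$, the sign is given by (i).
\end{proof}

\subsection{Proof of Theorem~\ref{mainLP} for $k\ge1/9$}

Suppose that $\gamma_\eps$ is a Larson--Penston solution. By \eqref{centre},
$\eps<\eps_F$. Since $Y<0$, Lemma~\ref{region} shows that the orbit stays in
$\cR$ for $z<1$. So, for $z\le1$, the function $\Phi$ can vanish on it only at
points of $\cL$. By Lemma~\ref{arcL}, $\Phi=N\delta$ is positive near the
centre, and $\Phi'>0$ on $\cL$. Hence $\Phi>0$ for $z<1$.

The sonic point lies on $\cL$, and so $\delta<0$ just before it. At that point
$\Lambda>0$ by \eqref{line}, while $\beta_*>0$ and $\mu_*>-1$ by
Lemma~\ref{arcL}. Then Lemma~\ref{BB} gives $\delta>0$ for small $x>0$, a
contradiction.

\subsection{Proof of Theorem~\ref{mainLP} for $k<1/9$}

Let $\cD=\cR\cap\{Y<Y_p,\ \delta>0\}$. Since $h(Y)\to-\infty$ as $Y\uparrow Y_p$,
its closure is a compact subset of $\{Y<Y_p\}$, on which $\Lambda\ge1-k$.

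By Lemmas~\ref{region} and \ref{arcL}, every $\gamma_\eps$ with $\eps<\eps_F$
starts in $\cD$, and while $z<1$ it can leave $\cD$ only through the part
$Y\ge Y_c$ of $\cL$. At the contact point $Y'=-(Y+2)K>0$, so $\delta'=0$ and
$\delta''<0$. This point cannot be reached from $\cD$, and therefore all exits
are transversal.

The set of $\eps\in[0,\eps_F)$ for which $\gamma_\eps$ leaves $\cD$ before $z=1$
is thus open. It contains $0$ by Lemma~\ref{region}.(iii). Let $[0,\eps_*)$ be
the component of $0$, put $\gamma=\gamma_{\eps_*}$, and take
$\eps_j\uparrow\eps_*$. As before, the values $z_j$ at the exit points $p_j$
tend to $1$, and Proposition~\ref{limit} applies.

If $\gamma$ were the Friedmann solution, we would have
$\mu_*=(3k-1)/(1+3k)<0$. Then $p_j\to(q_0,-2)$ by Proposition~\ref{limit}.(i),
whereas $Y>Y_c$ at $p_j$. So $\gamma$ lies in $\cD$. Since $q$ increases, it
ends on $\cL$. By Lemma~\ref{arcL}.(ii) and Proposition~\ref{limit}.(iii), it is
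analytic at $z=1$.

It remains to continue $\gamma$ for $z>1$. We show that it stays in
$\cR_-=\cR\cap\{Y<0\}$. Put
\begin{gather*}
T=-(Y+2)K-2\Phi,\qquad T_1=-T_q=kY^2-(1+3k)Y-2k(1-3k),\\
A=-(1-k)Y(Y+2)(1-k-kY).
\end{gather*}
By \eqref{idPhi} and \eqref{idK}, $\ell T=A+GT_1$. We claim that
\begin{equation}\label{ineq}
2\Lambda T>(1-q)GT_1\quad\mbox{at the points of $\cR_-$ where $T>0$.}
\end{equation}
This is clear if $T_1\le0$. Otherwise, $q>q_0$ and $-2<Y<0$ give
\[
G<\frac{1+k}{1+3k}(Y+2),\qquad T_1<(1+5k)|Y|,\qquad A>(1-k)^2|Y|(Y+2).
\]
For $k<1/9$ these imply $GT_1<2A$, that is $\ell T>\frac32GT_1$. On the other
hand, by \eqref{line},
\[
\Lambda>1-k-k(1+3k)q\ge\tfrac13(1+3k)(1-q)>\tfrac13(1-q)\,\ell .
\]
The middle inequality is affine in $q$ and holds at $q=q_0$ and at $q=0$.
Multiplying the two estimates we get \eqref{ineq}.

The last equation of \eqref{sis} is $(z-1)Y'=(z-1)T-2\Phi$. Differentiating it
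gives
\begin{multline*}
(z-1)Y''+\big(2z\Lambda+2\Phi_Y-(z-1)T_Y\big)Y'\\
=z(2\Lambda T-T_1q')+(Y+2)(1+5k+kY)q' .
\end{multline*}
If $z=1$ or $Y'=0$, then $zT=-(Y+2)K$, which is positive in $\cR_-$. In both
cases the right-hand side is positive, by \eqref{ineq}. At $z=1$ this and
Lemma~\ref{arcL}.(ii) give $Y'>0$. At a first later zero of $Y'$ it would give
$Y''>0$, which is impossible. So $Y'>0$ while $\gamma$ is in $\cR_-$. Then
$G'\ge-(1-q)\ell G$, and $G$ cannot vanish in finite time.

Finally, at the sonic point $Y<Y_p<-1<2kq$, so $w<0$. On $w=0$ with $q_0<q<0$,
\[
\Phi=-(1+k)q\big(1+3k+2k(1+2k)q\big)>0,
\]
and \eqref{w} gives $w'<0$ for $z>1$. Hence $Y<2kq<0$, and $\gamma$ could leave
$\cR_-$ only at the origin, which is invariant.

So $\gamma$ stays in the bounded region $\cR_-$ and exists for all $t$. There
$\Lambda>1-k$, and thus $z\to\infty$. Moreover $-2<Y<0$ and $V<0$. This ends the
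proof of Theorem~\ref{mainLP}. \qed

\begin{remark}
As $k\uparrow1/9$ the contact point $Y_c$ tends to the Friedmann point, and this
is the origin of the threshold. For the numerical continuation of the
Larson--Penston branch in $k$, see \cite{OP,Ha}. Our claim concerns the proof
of the threshold, and not priority for its numerical value.
Theorem~\ref{mainLP} says nothing about solutions with $\eps>\eps_F$, whose
density has a local minimum at the centre.
\end{remark}

\end{document}
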